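\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\ut}{\underline{t}}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{Ampleness of Automorphic Line Bundles on Shimura Varieties with Parahoric Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract} Let $X$ be the special fiber of a Shimura variety of Hodge type, at any prime $p$ and with any parahoric level. We determine which automorphic line bundles are nef on a compactification of $X$, and we deduce an ampleness criterion. The nef cone is simplicial, and its walls are indexed by nodes of the affine Dynkin diagram. Outside two explicit local types, the walls are given by the inequalities that Tian--Xiao conjectured and Yang proved for $U(2)$ Shimura varieties with good reduction. We also find the walls for the two remaining types.

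\tableofcontents

\section{Introduction}

\noindent\textbf{Motivation}: An automorphic line bundle that is ample in characteristic $0$ can lose this property modulo $p$. Since vanishing theorems for coherent cohomology rest on ampleness, one would like to know the ample cone of the special fiber exactly. For Hilbert and $U(2)$ Shimura varieties with good reduction, Yang \cite{Y1} proved that $\sum_\beta t_\beta[\omega_\beta]$ is ample precisely when
\begin{equation}\label{TX}
p^{n_\beta}t_\beta>t_{\sigma^{-n_\beta}\beta}\quad\text{for all }\beta .
\end{equation}
Here $\beta$ runs over the embeddings of signature $(1,1)$, and $\sigma^{-n_\beta}\beta$ is the preceding such embedding in the Frobenius orbit. We extend this theorem to all groups of Hodge type, to all primes, including ramified ones, and to all parahoric levels.

\medskip
\noindent\textbf{Setting}: Fix a Shimura datum of Hodge type, a prime $p$, and a parahoric model $\cG$ of its group over $\mathbb{Z}_p$. Let $X$ be the geometric special fiber of the integral model. In general it is singular, with several irreducible components meeting each other.

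The Frobenius $\sigma$ acts on the affine Dynkin diagram of the group over $\breve{\Q}_p$. Call a node \emph{active} if the Hodge cocharacter is nontrivial on its component. For an active node $s$, let $n_s\ge1$ be minimal with $\sigma^{-n_s}s$ active. Let $J^+$ be the set of active nodes whose vertices are fixed by $\cG$. Each $s\in J^+$ gives a partial Hodge class $[\omega_s]\in\Pic(X)_\Q$, and we show that these span all automorphic classes.

We call $s$ \emph{exceptional} if $\sigma^{n_s}s=s$ and its component has type $\tilde A_{r-1}$ with coweight $\varpi_1^\vee$ or $\varpi_{r-1}^\vee$. When there are no such nodes, our result reads as follows.

\begin{theorem}\label{intro}
Suppose that no node of $J^+$ is exceptional. Then $\sum_{s\in J^+}t_s[\omega_s]$ is ample on $X$ if and only if
\[
p^{n_s}t_s>t_{\sigma^{-n_s}s}\quad\text{for all }s\in J^+ .
\]
\end{theorem}

Theorem \ref{main} also gives the inequalities at exceptional nodes. At hyperspecial level they agree with the ones above, but in general they do not.

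\medskip
\noindent\textbf{Remark} (\emph{about the history})
\begin{enumerate}
\item Andreatta--Goren \cite{AG} treated Hilbert modular surfaces. Tian--Xiao \cite{TX} conjectured (\ref{TX}) and proved that it is necessary. Yang \cite{Y1} proved that it is sufficient.
\item The closest later work is \cite{Y2}. There Yang treats unitary Shimura varieties and their flag spaces at hyperspecial level, when the simply connected group at $p$ is an unramified Weil restriction of $SL_n$. Our theorem contains his criterion on the Shimura variety itself. We do not consider flag spaces.
\item For other groups with good reduction, sufficient conditions for positivity are given in \cite{BGKS,Al,Go}. We know of no earlier general criterion with bad reduction.
\end{enumerate}

\noindent\textbf{Remark} (\emph{on the result})
\begin{enumerate}
\item Here is the case of Hilbert modular varieties with Iwahori level.
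\begin{theorem}\label{Hilbert}
Let $F\ne\Q$ be totally real with $p$ unramified. Let $X$ be the special fiber of the Hilbert modular variety of level $\Gamma_0(p)$, with universal isogeny $A\to A'$. Then $\sum_\beta (t_\beta[\omega_{A,\beta}]+t'_\beta[\omega_{A',\beta}])$ is ample if and only if, for every embedding $\beta$,
\[
\begin{cases}
pt_\beta>t_{\sigma^{-1}\beta}\ \text{ and }\ pt'_\beta>t'_{\sigma^{-1}\beta}, &\text{if }\sigma\beta\ne\beta,\\
pt_\beta+t'_\beta>0\ \text{ and }\ t_\beta+pt'_\beta>0, &\text{if }\sigma\beta=\beta.
\end{cases}
\]
\end{theorem}
\item The facts we use about integral models are listed in Section \ref{structures}. One of them, the extension of the shtuka to the boundary, comes from the preprint \cite{MW}. It is not needed when $X$ is proper.
\end{enumerate}

\noindent\textbf{Strategy of the proof}: As in \cite{Y1}, the ample Hodge bundle reduces the problem to nefness. We replace the induction over strata and auxiliary Shimura varieties by an argument with the whole $F$-crystal.
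\begin{enumerate}
\item (\emph{Growth of lattices}) Let $M$ be an $F$-crystal on a complete curve. The degree of the relative determinant of $M$ and $\varphi^nM$ equals $1+p+\dots+p^{n-1}$ times a fixed number. It is also bounded below by a linear function of $n$. So that number is nonnegative. This gives one nef class for each node.
\item (\emph{Test curves}) We move one vertex of an alcove and keep the other active vertices fixed. This gives rational curves in the basic locus, generalizing those of Moret-Bailly \cite{MB} and Tian--Xiao \cite{TX}. They are dual to the nef classes.
\item (\emph{Exceptional nodes}) At these nodes the construction of rational curves is not available. We use one-dimensional Kottwitz--Rapoport strata instead, and a partial Hasse invariant gives the matching nef classes.
\end{enumerate}

\noindent\textbf{Generalizations}: The proof applies to any scheme with properties (S1)--(S4) below. We have not verified them outside Hodge type.

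\medskip
\noindent\textbf{Outline}: Section \ref{setup} defines the automorphic classes and states the full theorem. Section \ref{KR} constructs the test curves and proves necessity. Section \ref{suff} proves sufficiency, and Section \ref{examples} works out the classical cases.

\section{Shimura Varieties of Hodge Type}\label{setup}

\subsection{Notations}

\begin{itemize}
\item Let $k=\overline{\mathbb{F}}_p$, $W=W(k)$ and $L=W[1/p]$, and write $\sigma$ for Frobenius. We replace all $k$-schemes by their perfections. This does not affect $\Pic_\Q$, nefness or ampleness. A \emph{curve} in a scheme is a morphism to it from the perfection of a smooth connected projective curve.
\item Let $G/\Q_p$ be the group of the Shimura datum, and let $G^{\rm ad}_L=\prod G_i$ be the decomposition into $L$-simple factors. Put $K=\cG(W)$. Choose a $\sigma$-stable alcove in a $\sigma$-stable apartment, with Iwahori subgroup $I\subseteq K$.
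\item Let $\widetilde W$ be the Iwahori--Weyl group and $\bS$ its set of simple reflections. We view $\bS$ as the affine Dynkin diagram, whose components correspond to the $G_i$. For $s$ in the $i$-th component, let $v_s$ be the vertex opposite the wall $s$ in the alcove of $G_i$. The group $P_s=I\cup IsI$ moves $v_s$ and fixes every other $v_u$. Put $J=\{s\in\bS: K\text{ fixes }v_s\}$. This set is $\sigma$-stable and meets every component.
\item Let $\Lambda_s\subset\operatorname{Lie}G_i$ be the Lie algebra of the parahoric group scheme of $G_i$ at $v_s$. Then $\sigma\Lambda_s=\Lambda_{\sigma s}$. The stabilizer of $\Lambda_s$ in $G_i(L)$ is bounded and contains the stabilizer of $v_s$, so the two are equal.
\item Let $\mathrm{Fl}$ and $\mathrm{Gr}$ be the Witt vector affine flag varieties with $k$-points $G(L)/I$ and $G(L)/K$ \cite{Zhu,BS}.
\end{itemize}

\subsection{Shimura datum}

Let $\mu$ be the Hodge cocharacter, with its sign chosen so that (S1) below holds. It determines a finite Weyl group orbit $O$ of translations $e^\nu\in\widetilde W$. The admissible set is
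\[
\Adm=\{w\in\widetilde W: w\le e^\nu\text{ for some }\nu\in O\}.
\]
It contains a unique element $\tau$ of length zero, which acts on $\bS$ by conjugation. We write this action as $s\mapsto\tau(s)$ and fix a lift $\dot\tau\in G(L)$.

Let $\cA=K\Adm K/K\subset\mathrm{Gr}$. Each $Ke^\nu K$ is a union of sets $Ie^{\nu'}K$ with $\nu'\in O$. Taking closures gives
\begin{equation}\label{KAK}
K\Adm K=I\Adm K .
\end{equation}

A component of $\bS$ is \emph{active} if the $e^\nu$ act nontrivially on the apartment of the corresponding $G_i$. Elements of $\Adm$ fix $v_s$ for every inactive $s$. Let $\bS^+$ be the set of active nodes and put $J^+=J\cap\bS^+$. With $n_s$ as in the introduction, define for $s\in\bS^+$
\[
q_s=p^{n_s},\qquad \rho s=\sigma^{-n_s}s,\qquad \theta s=\tau(\rho^{-1}s).
\]
Both $\rho$ and $\theta$ are permutations of $\bS^+$, and $q_s$ depends only on the component of $s$.

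The Coxeter group of a component is the affine Weyl group of a reduced root system, and $O$ projects to an orbit of coweights of that system. The \emph{type} of the component refers to this root system and this orbit.

\begin{definition}
An active node $s$ is \emph{exceptional} if $\rho s=s$ and its component has type $(\tilde A_{r-1},\varpi_1^\vee)$ or $(\tilde A_{r-1},\varpi_{r-1}^\vee)$ for some $r\ge2$. It is then a \emph{Lubin--Tate node} if $\rho$ is the identity on this component, and a \emph{unitary node} otherwise.
\end{definition}

On such a component, $\tau$ rotates the cycle by one step. In the Lubin--Tate case $\theta=\tau$ on the component. In the unitary case $r\ge3$ and $\rho$ is the reflection through $s$. Then $\theta$ interchanges $s$ and $\tau(s)$, and $\tau(s)$ is not exceptional.

\subsection{Additional structures on $X$}\label{structures}

A \emph{$\cG$-shtuka} on a perfect scheme $S$ is a $\cG$-torsor $\cE$ over $W(\mathcal{O}_S)$ with an isomorphism $\varphi:\sigma^*\cE[1/p]\simeq\cE[1/p]$. It is \emph{bounded by $\mu$} if each geometric fiber has the form $(\cG,b\sigma)$ with $b$ mapping into $\cA$.

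Let $X$ be the special fiber over $k$ of the Pappas--Rapoport integral model, with sufficiently small level away from $p$. This model exists for every $p$ and $\cG$ \cite{PR,DHKZ1}. We use the following four results.

\begin{itemize}
\item[(S1)] (\emph{Shtuka}) $X$ carries a $\cG$-shtuka bounded by $\mu$. It extends to a projective scheme $\Xb$ containing $X$ as a dense open subscheme.

The shtuka is constructed in \cite{PR,DHKZ1}. If $X$ is proper, take $\Xb=X$. Otherwise Mao--Wu \cite{MW} extend it to a log shtuka on a toroidal compactification, and on the special fiber this is a shtuka in the usual sense. Take the closure of $X$ and apply Chow's lemma. The bound persists because it is a closed condition.

\item[(S2)] (\emph{Hodge bundle}) There is an abelian scheme $A/X$ with $\det\omega_A$ ample. Up to duality and Frobenius twist, its Dieudonn\'e module is the $F$-crystal associated with $\cE$ and a representation of $\cG$.

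Indeed, by construction $X$ is finite over a Siegel moduli scheme, compatibly with shtukas. The Hodge bundle is ample there \cite[Chapter V]{FC}.

\item[(S3)] (\emph{Uniformization}) There is a morphism
\[
\{g\in\mathrm{Gr}: g^{-1}\dot\tau\sigma(g)\in K\Adm K\}\longrightarrow X
\]
under which $\cE$ pulls back to the tautological shtuka $(g\cG,\dot\tau\sigma)$.

This follows from the nonemptiness of the basic locus \cite{KMS} and the description of $X$ as a fiber product over the stack of $G$-isocrystals \cite{DHKZ2}.

\item[(S4)] (\emph{Deformation}) Let $R=k[[z^{1/p^\infty}]]$, and let $x\in X(k)$ have shtuka $(\cG,b\sigma)$. Let $u\in G(W(R)[1/p])$ be congruent to $1$ modulo $[z]$, with $(\cG,ub\sigma)$ bounded by $\mu$. Then some $\operatorname{Frac}(R)$-point of $X$ specializing to $x$ has shtuka $(\cG,ub\sigma)$.

This is a case of the identification of the completion at $x$ with the completion of the moduli space of local shtukas. That identification is part (c) of \cite[Conjecture 4.2.2]{PR}, proved for Hodge type in \cite{PR,DHKZ1}.
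\end{itemize}

\subsection{Automorphic classes}

The modification $\varphi(\sigma^*\cE)$ of $\cE$ defines a morphism $\zeta:\Xb\to[L^+\cG\backslash\cA]$, where $L^+\cG$ is the positive loop group. An \emph{automorphic class} is an element of $\zeta^*\Pic([L^+\cG\backslash\cA])_\Q$, or its restriction to $X$. At hyperspecial level $\cA$ is the flag variety of $\mu$, and these are the usual automorphic line bundles.

By a \emph{lattice} we mean a finite locally free $W(\mathcal{O}_S)$-module spanning a given $W(\mathcal{O}_S)[1/p]$-module. For two lattices $M,N$ in the same module, put
\[
[M:N]=\det(M/N_0)-\det(N/N_0)\in\Pic(S),
\]
where $N_0$ is a common sublattice and $\det$ is the determinant of Bhatt--Scholze \cite[Theorem 5.7]{BS}. This determinant is functorial and additive in exact sequences, and it is the usual one on vector bundles over $S$. Hence $[M:N]+[N:N']=[M:N']$. For fixed $M$, the class $[M:N]$ is ample on the Grassmannian of lattices $N$ \cite[Theorem 8.3]{BS}.

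If $M$ is the Dieudonn\'e module of $A$, then $[M:\varphi M]$ is a positive multiple of $\det\omega_A$. So by (S2) some automorphic class is ample on $X$.

Now consider any $\cG$-shtuka bounded by $\mu$. For $s\in J$, let $M_s=\cE\times^{\cG}\Lambda_s$. This is a lattice in one summand of the adjoint isocrystal. Write $\varphi M$ for $\varphi(\sigma^*M)$, and choose $m\ge1$ with $\sigma^m=1$ on $\bS$. Define
\[
M'_s=\varphi M_{\sigma^{-1}s},\qquad [\omega_s]=[M_s:M'_s],\qquad \cL_s=\frac{[M_s:\varphi^mM_s]}{p^m-1}.
\]

\begin{lemma}\label{relations}
(1) If $s,u\in J^+$ lie in the same component, then $[M_s:M'_u]=q_u\cL_{\rho u}-\cL_s$. In particular,
\begin{equation}\label{omegaL}
[\omega_s]=q_s\cL_{\rho s}-\cL_s .
\end{equation}
(2) For the tautological shtuka in (S3), $\cL_s=[\Lambda_s:g\Lambda_s]$.
\end{lemma}

\begin{proof}
For any lattice $M$ in one summand, put $\cL(M)=[M:\varphi^mM]/(p^m-1)$. Since $[\varphi M:\varphi N]=p[M:N]$, we have
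\[
\cL(\varphi M)=p\cL(M),\qquad \cL(N)-\cL(M)=[M:N].
\]
Thus $[M_s:M'_u]=p\cL_{\sigma^{-1}u}-\cL_s$. For inactive $v\in J$ we have $M_v'=M_v$, so $\cL_v=p\cL_{\sigma^{-1}v}$. This gives (1). For (2), note that $\cL$ vanishes on the constant lattice $\Lambda_s$.
\end{proof}

The system (\ref{omegaL}) is invertible, so the $[\omega_s]$ and the $\cL_s$, for $s\in J^+$, have the same span.

\begin{lemma}\label{dimension}
The automorphic classes on $\Xb$ form a space of dimension at most $\#J^+$.
\end{lemma}

\begin{proof}
Let $\mathcal{N}$ be an equivariant line bundle on $\cA$ with degree zero on those curves $\tau P_s/I$, $s\in J^+$, that map into $\cA$. For a reduced expression $e^\nu=\tau s_1\cdots s_l$, the Demazure variety $\tau P_{s_1}\times^I\cdots\times^IP_{s_l}/I$ is an iterated $\mathbb{P}^1$-bundle with sections. All $s_j$ are active, and the $j$-th coordinate line is contracted in $\mathrm{Gr}$ if $s_j\notin J$. So $\mathcal{N}$ has degree zero on every coordinate line, and its pullback is trivial.

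By (\ref{KAK}) these varieties cover $\cA$. Thus $\mathcal{N}$ is numerically trivial, and hence torsion because $k=\overline{\mathbb{F}}_p$. As $\cA$ is connected, an equivariant structure on the trivial bundle is a character of $L^+\cG$. Therefore
\[
\dim\Pic([L^+\cG\backslash\cA])_\Q\le\#J^++\dim X^*(\cG_k)_\Q .
\]

The stack carries a torsor $\cE$ and its modification $\cE'$. For $\chi\in X^*(\cG_k)_\Q$, the class $\chi(\cE')-p\,(\sigma^{-1}\chi)(\cE)$ is killed by $\zeta^*$, since $\zeta^*\cE'=\sigma^*\cE$. The group $I$ acts on its fiber at $\tau$ through $\tau\chi-p\sigma^{-1}\chi$. This is nonzero for $\chi\ne0$, because $\tau$ and $\sigma$ act on the characters of $I$ through a finite group. So $\dim\ker\zeta^*\ge\dim X^*(\cG_k)_\Q$.
\end{proof}

\subsection{Statement of the Main Theorem}

For $\ut\in\Q^{J^+}$, put $[\omega^{\ut}]=\sum_{s\in J^+} t_s[\omega_s]$, and set $t_u=0$ for $u\notin J^+$. For $s\in J^+$ define
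\[
f_s(\ut)=
\begin{cases}
q_st_s-t_{\rho s}, &\text{if $s$ is not exceptional},\\[2pt]
\sum_{j=0}^{r-1}q_s^{-j}\,t_{\tau^{-j}(s)}, &\text{if $s$ is a Lubin--Tate node of type }\tilde A_{r-1},\\[2pt]
q_s(q_s-1)t_s+q_st_{\tau^{-1}(s)}-t_{\tau(s)}, &\text{if $s$ is a unitary node}.
\end{cases}
\]

\begin{theorem}\label{main}
The classes $[\omega_s]$, $s\in J^+$, form a basis of the automorphic classes on $\Xb$. Moreover:
\begin{enumerate}
\item $[\omega^{\ut}]$ is nef on $\Xb$ if and only if $f_s(\ut)\ge0$ for all $s\in J^+$.
\item $[\omega^{\ut}]$ is ample on $X$ if $f_s(\ut)>0$ for all $s\in J^+$.
\item The converse of (2) holds if $X$ is proper, or if $J^+$ has no Lubin--Tate node. In all cases, the strict inequalities hold if $[\omega^{\ut}]$ is the pullback of an ample class on a compactification of $X$ dominated by $\Xb$.
\end{enumerate}
\end{theorem}

Some restriction is needed in (3), since every line bundle on the affine modular curve is ample. Theorem \ref{intro} is a special case of Theorem \ref{main}.

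\section{The Kottwitz--Rapoport Stratification}\label{KR}

\subsection{Definition and description of small strata}

Let $Y\to\Xb$ classify the reductions of $\cE$ to $I$ for which the relative position of $\varphi$ lies in $\Adm$. It is closed in a bundle with fiber the flag variety $\mathcal{B}=K/I$, and it is stratified by relative position. On $Y$ the objects $M_s$, $[\omega_s]$, $\cL_s$ are defined for all $s\in\bS$, and Lemma \ref{relations} holds with $J=\bS$.

The next lemma is due to He \cite{He}. We include a short proof.

\begin{lemma}\label{surjective}
The morphism $Y\to\Xb$ is surjective.
\end{lemma}

\begin{proof}
Let $b\in K\Adm K$. We need the closed set
\[
\Gamma=\{(gI,g'I)\in\mathcal{B}\times\mathcal{B}: g^{-1}bg'\in I\Adm I\}
\]
to meet the graph of Frobenius. By (\ref{KAK}), $\Gamma$ surjects onto the first factor. Choose an irreducible closed subvariety of $\Gamma$ that is surjective and generically finite over this factor. Its class is a nonnegative combination of products of Schubert classes, in which $[\mathcal{B}\times\mathrm{pt}]$ occurs. The graph has nonnegative intersection with each of these products, and positive intersection with $[\mathcal{B}\times\mathrm{pt}]$.
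\end{proof}

The following is a form of a result of G\"ortz--He--Rapoport \cite{GHR}.

\begin{lemma}\label{admissible}
Let $s\in\bS^+$. Then $s\tau\in\Adm$. If $s$ is not exceptional, then $P_sP_{\theta s}\dot\tau\subseteq I\Adm I$.
\end{lemma}

\begin{proof}
The set $\Adm\tau^{-1}$ is a product over the components. So we may work in one active component, and regard $O$ as an orbit of nonzero coweights. Write $e^\nu=w_\nu\tau$. The letter $s$ is missing from $w_\nu$ only if $w_\nu v_s=v_s$, that is, only if $\nu=v_s-\tau^{-1}v_s$. Since $\#O\ge2$, we get $s\tau\in\Adm$.

Put $u=\theta s$. The second assertion follows if $u=s$, or if $u$ lies in another component. If $u\ne s$ lies in the same component and commutes with $s$, the rank is at least two. Then $\#O\ge3$, some $w_\nu$ contains both letters, and $su\tau\in\Adm$.

Suppose finally that $s,u$ are adjacent and $su\tau\notin\Adm$. In a reduced word for $w_\nu$, no $s$ precedes a $u$. So $w_\nu=xy$, where $x$ fixes $v_s$ and $y$ fixes $v_u$. The points $v_s=xv_s$ and $\tau^{-1}v_u+\nu=xv_u$ then lie in one closed alcove. Hence
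\[
\langle\alpha,\tau^{-1}v_u-v_s+\nu\rangle\le1\quad\text{for all roots $\alpha$ and all $\nu\in O$}.
\]
For each $\alpha$, some $\nu\in O$ has $\langle\alpha,\nu\rangle\ge1$. It follows that $\tau^{-1}v_u=v_s$ and that $\nu$ is minuscule. Thus $\theta s=\tau(s)$, which means $\rho s=s$.

If $\langle\alpha,\nu\rangle=1$, the points $v_s$ and $v_s+\nu$ can share a closed alcove only if $\langle\alpha,v_s\rangle\in\mathbb{Z}$. So $s$ and $\tau(s)$ are adjacent special nodes. This happens only in type $\tilde A_{r-1}$. There the coweight $\varpi_j^\vee$ gives a rotation by $j$ steps, so $j\in\{1,r-1\}$ and $s$ is exceptional.
\end{proof}

\begin{lemma}\label{Hasse}
Let $u$ be a node in a component of type $(\tilde A_{r-1},\varpi_1^\vee)$ or $(\tilde A_{r-1},\varpi_{r-1}^\vee)$. There is a line bundle on $Y$ of class
\[
\tfrac1{2r}\big([\omega_{\tau^{-1}(u)}]-[\omega_u]\big)
\]
with a section $h_u$ that vanishes exactly where $M_u=M'_{\tau^{-1}(u)}$.
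\end{lemma}

\begin{proof}
Since $\tau$ rotates the component nontrivially, the classification of simple groups over $L$ gives $G_i\simeq\operatorname{Res}_{L'/L}PGL_r$. Let $\pi$ be a uniformizer of $L'$. The alcove is a chain of $\mathcal{O}_{L'}$-lattices $V_j\supset V_{j+1}$ with $V_{j+r}=\pi V_j$, and $\Lambda_j=\operatorname{End}(V_j)/\mathcal{O}_{L'}$. After dualizing if necessary, the $e^\nu$ are the permutations of $\operatorname{diag}(\pi,1,\dots,1)$, and $\tau V_j=V_{j+1}$.

On the admissible locus in $\mathrm{Fl}$ we therefore have $gV_j\subset V_j$, and $Q_j=V_j/gV_j$ is a line bundle. The natural map $Q_j\to Q_{j-1}$ vanishes exactly where $V_j=gV_{j-1}$. Scalars act trivially on $Q_{j-1}\otimes Q_j^{-1}$. So this line bundle and its section are $I$-equivariant, and they pull back to $Y$. This defines $h_j$.

To find its class, compare $\operatorname{End}(V_j)$ and $\operatorname{End}(gV_j)$ with their common sublattice $V_j^\vee\otimes gV_j$. With a bar denoting reduction modulo $\pi$, the two quotients are $\overline{V_j}^{\,\vee}\otimes Q_j$ and $Q_j^{-1}\otimes\overline{gV_j}$. The class $D=\det\overline V=[V:\pi V]$ does not depend on the lattice $V$. We obtain the equivariant identity
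\begin{equation}\label{adjoint}
[\Lambda_j:g\Lambda_j]=2r[Q_j]-2D .
\end{equation}
Subtracting the identities for $j-1$ and $j$ proves the lemma.
\end{proof}

\subsection{Test curves}

For $\lambda\in\Q^{\bS^+}$, put $\cL^\lambda=\sum\lambda_u\cL_u\in\Pic(Y)_\Q$. For $s\in\bS^+$, let $e_s$ be the length of its $\theta$-orbit, and define
\[
\ell_s(\lambda)=
\begin{cases}
\lambda_s, &\text{if $s$ is not exceptional},\\
\sum_{j=0}^{e_s-1}q_s^{-j}\lambda_{\theta^{-j}s}, &\text{if $s$ is exceptional}.
\end{cases}
\]

\begin{proposition}\label{curves}
For each $s\in\bS^+$ there are a curve $C_s\to Y$ and a number $c_s>0$ such that $(\cL^\lambda\cdot C_s)=c_s\ell_s(\lambda)$ for all $\lambda$. The image of $C_s$ in $\Xb$ meets $X$. It lies in $X$ if $s$ is not a Lubin--Tate node.
\end{proposition}

\begin{proof}
Write $d_u=(\cL_u\cdot C_s)$. Let $F=\operatorname{Ad}(\dot\tau)\circ\sigma$, and let $n\ge1$ be minimal with $\sigma^ns$ active. Then $F^n$ takes $s$ to $\theta s$. For $g_0$ in the simply connected cover of the factor containing $s$, put
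\[
g=g_0F(g_0)\cdots F^{n-1}(g_0).
\]
The terms lie in distinct simple factors, and all but the first of these factors are inactive. In particular the terms commute, so
\begin{equation}\label{lang}
g^{-1}\dot\tau\sigma(g)=g_0^{-1}F^n(g_0)\dot\tau .
\end{equation}
Suppose $g_0I$ runs over a curve on which (\ref{lang}) lies in $I\Adm I$. Then (S3) gives a curve in $Y$ lying over $X$. By Lemma \ref{relations}(2), for active $u$ we have $d_u>0$ if $g_0v_u$ moves, and $d_u=0$ otherwise.

\medskip
\textbf{Case 1}: $s$ is not exceptional. Let $g_0I$ run over $P_s/I$. Then (\ref{lang}) lies in $P_sP_{\theta s}\dot\tau$, which is allowed by Lemma \ref{admissible}. We get $d_s>0$, and $d_u=0$ for all other active $u$.

\medskip
For exceptional $s$ we will find a curve on which the relative position is at most $\tau s=(\theta s)\tau$. On such a curve $M'_u=M_{\tau(u)}$ for all $u\ne s$. Lemma \ref{relations}(1) then gives
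\[
q_vd_{\theta^{-1}v}=d_v\quad\text{for all active }v\ne\theta s .
\]
So $d$ vanishes outside the $\theta$-orbit of $s$, and $d_{\theta^{-j}s}=q_s^{-j}d_s$ for $0\le j<e_s$. It therefore suffices to find such a curve with $d_s>0$.

\medskip
\textbf{Case 2}: $s$ is a unitary node. The parahoric $P$ generated by $P_s$ and $P_{\theta s}$ has a flag variety $P/I$ of type $A_2$, on which $F^n$ acts as a Frobenius. Let $g_0I$ run over a component of the closed Deligne--Lusztig curve $g_0^{-1}F^n(g_0)\in P_{\theta s}$. The relative position is at most $(\theta s)\tau$, which is admissible. One of $g_0v_s$ and $g_0v_{\theta s}$ moves, so $d_s=q_sd_{\theta s}>0$.

\medskip
\textbf{Case 3}: $s$ is a Lubin--Tate node. We first check that no $b\in I(\theta s)\tau I$ is $\sigma$-conjugate to $\dot\tau$. Consider the word $\theta s,F(\theta s),F^2(\theta s),\dots$. Its letters in each component run around the cycle in order. No braid or commutation relation applies within a component, so the word is reduced. Hence $b\sigma(b)\cdots\sigma^{N-1}(b)$ lies in a double coset of length $N$. If $b$ were $h^{-1}\dot\tau\sigma(h)$, this length would be at most twice that of $h$, for every $N$.

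Let $x\in X(k)$ be the image of $g=1$ in (S3). Using a root subgroup, choose a morphism $\gamma$ from $\mathbb{A}^1_W$ to the group scheme of $P_{\theta s}$, with $\gamma(0)=1$ and nonconstant image in $P_{\theta s}/I$. Apply (S4) with $u=\gamma([z])$ and $b=\dot\tau$. This gives a point of $Y$ of relative position $\tau s$, whose closure $Z$ contains a closed point $y$ above $x$. The relative position on $Z$ is at most $\tau s$. By the previous paragraph it equals $\tau$ at $y$.

Take a curve in $Z$ through $y$ with generic position $\tau s$. On it, the section $h_{\tau(s)}$ of Lemma \ref{Hasse} vanishes at $y$ but not identically. Since $\rho$ is the identity on this component,
\[
0<\big(([\omega_s]-[\omega_{\tau(s)}])\cdot C_s\big)=(q_s-1)(1-q_s^{1-r})\,d_s .\qedhere
\]
\end{proof}

\subsection{Necessity of the ampleness criterion}

Let $(\varepsilon_u)$ be the standard basis of $\Q^{\bS^+}$. Put $\eta_u=\varepsilon_u-q_u^{-1}\varepsilon_{\theta u}$ if $\theta u$ is exceptional, and $\eta_u=\varepsilon_u$ otherwise.

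\begin{lemma}\label{linear}
(1) We have $\ell_u(\eta_u)>0$, and $\ell_s(\eta_u)=0$ for $s\ne u$.

(2) On the subspace $\Q^{J^+}$, each $\ell_u$ is zero or a positive multiple of some $\ell_s$ with $s\in J^+$.

(3) For $\ut\in\Q^{J^+}$, define $\lambda\in\Q^{J^+}$ by $\lambda_{\rho s}=q_st_s-t_{\rho s}$. Then $[\omega^{\ut}]=\cL^\lambda$, and $f_s(\ut)$ is a positive multiple of $\ell_{\rho s}(\lambda)$.
\end{lemma}

\begin{proof}
We check (1) on each $\theta$-orbit, writing $q=q_u$. It is clear if the orbit has no exceptional node. On an orbit $\{s,u\}$ with $s$ unitary,
\[
\ell_s=\lambda_s+q^{-1}\lambda_u,\quad \ell_u=\lambda_u,\quad \eta_s=\varepsilon_s,\quad \eta_u=\varepsilon_u-q^{-1}\varepsilon_s .
\]
On a Lubin--Tate orbit, the two terms of $\ell_s(\eta_u)$ cancel unless $s=u$, and $\ell_u(\eta_u)=1-q^{-r}$.

For (2), let $u\notin J^+$, so that $\lambda_u=0$. Then $\ell_u=0$ if $u$ is not exceptional, and $\ell_u=q^{-1}\ell_{\theta^{-1}u}$ if it is. Iterating, we reach a node that is in $J^+$ or is not exceptional.

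The first part of (3) is (\ref{omegaL}). The second is clear for non-exceptional $s$. On a Lubin--Tate component, $\lambda=(q-1)\ut$. For a unitary node, $\lambda_s=(q-1)t_s$ and $\lambda_{\tau(s)}=qt_{\tau^{-1}(s)}-t_{\tau(s)}$.
\end{proof}

By Lemma \ref{linear}(1) and Proposition \ref{curves}, the $\cL_u$ with $u\in\bS^+$ are linearly independent on $Y$. With Lemma \ref{dimension}, this proves the assertion about the basis in Theorem \ref{main}.

Let $s\in J^+$. The degree of $[\omega^{\ut}]$ on $C_{\rho s}$ is a positive multiple of $f_s(\ut)$, so nefness implies $f_s(\ut)\ge0$. The image of $C_{\rho s}$ in $\Xb$ is not a point, because $\cL_{\rho s}$ has positive degree on it. Under either of the first two hypotheses of Theorem \ref{main}(3), this image is a complete curve in $X$. In any case it meets $X$, so it is not contracted in any compactification of $X$. This proves part (3).

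\section{Sufficiency of the ampleness criterion}\label{suff}

We first prove nefness on $Y$ of the classes $\cL^{\eta_u}$, and then deduce parts (1) and (2) of Theorem \ref{main}.

\begin{proof}
\textbf{Step 1} (A linear lower bound) Let $C$ be the perfection of a smooth connected projective curve, and let $N$ be a lattice on $C$. We claim that there is a constant $B$, depending only on the vector bundle $\overline N=N/pN$, such that
\begin{equation}\label{bound}
\deg[N:N']\ge-aB\quad\text{for every lattice $N'$ with }p^aN\subseteq N'\subseteq N .
\end{equation}

The bundle $\overline N$ embeds in a sum of copies of an ample line bundle. So the degrees of its locally free subsheaves are bounded above, say by $\deg\overline N+B$.

Put $N_j=N\cap p^{-j}N'$, so that $N_0=N'$ and $N_a=N$. Suppose that $N_j$ is a lattice, and consider the map $\overline{N_j}\to\overline N$. The local rings of $C$ are valuation rings. Hence the image $H_j$ is locally free and the kernel $K_j$ is a subbundle. The preimage of $K_j$ in $N_j$ is $N_j\cap pN=pN_{j+1}$. Lifting a local basis adapted to $K_j$ shows that $N_{j+1}$ is a lattice, with $N_{j+1}/N_j\simeq K_j$.

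Since $[pN:pN_j]=[N:N_j]$, we have $\det\overline{N_j}=[N_j:pN_j]=[N:pN]=\det\overline N$. Therefore
\[
\deg[N_{j+1}:N_j]=\deg\overline N-\deg H_j\ge-B .
\]
Summing over $j$ gives (\ref{bound}).

\medskip
\noindent\textbf{Step 2} (Every $\cL_s$ is nef) Let $C$ be a curve in $Y$. Write $M=M_s|_C$, $\Phi=\varphi^m$ and $d_s=(\cL_s\cdot C)$. Then
\[
\deg[M:\Phi^nM]=\sum_{j=0}^{n-1}p^{mj}\deg[M:\Phi M]=(p^{mn}-1)\,d_s .
\]
Choose $c$ with $p^cM\subseteq\Phi M\subseteq p^{-c}M$. By induction, $p^{cn}M\subseteq\Phi^nM\subseteq p^{-cn}M$. Apply (\ref{bound}) to $N=p^{-cn}M$, $N'=\Phi^nM$ and $a=2cn$. Since $\overline N\simeq\overline M$, the constant $B$ does not depend on $n$, and we find
\[
(p^{mn}-1)\,d_s\ge-cn\,(2B+\deg\overline M)\quad\text{for all }n\ge1 .
\]
Letting $n\to\infty$ gives $d_s\ge0$.

\medskip
\noindent\textbf{Step 3} (Exceptional nodes) Let $s$ be exceptional and put $q=q_s$. We show that $q\cL_{\theta^{-1}s}-\cL_s$ is nef. Let $C$ be a curve in $Y$, and consider the section $h_s$ of Lemma \ref{Hasse}. Recall that $\rho s=s$ and $\rho\tau^{-1}(s)=\theta^{-1}s$.

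If $h_s$ vanishes on $C$, then $M_s=M'_{\tau^{-1}(s)}$ on $C$. Lemma \ref{relations}(1) gives $qd_{\theta^{-1}s}=d_s$.

Otherwise the line bundle of $h_s$ has nonnegative degree on $C$. By (\ref{omegaL}), this says
\[
qd_{\theta^{-1}s}-d_{\tau^{-1}(s)}\ge(q-1)d_s .
\]
All $d_u$ are nonnegative by Step 2, and $q\ge2$. So $qd_{\theta^{-1}s}\ge d_s$ in this case too.

\medskip
\noindent\textbf{Step 4} (The nefness criterion) By Steps 2 and 3, every $\cL^{\eta_u}$ is nef on $Y$. Suppose $f_s(\ut)\ge0$ for all $s\in J^+$, and write $[\omega^{\ut}]=\cL^\lambda$. Parts (2) and (3) of Lemma \ref{linear} give $\ell_u(\lambda)\ge0$ for all $u\in\bS^+$. By part (1),
\[
\cL^\lambda=\sum_{u\in\bS^+}\frac{\ell_u(\lambda)}{\ell_u(\eta_u)}\,\cL^{\eta_u},
\]
so $\cL^\lambda$ is nef on $Y$. The morphism $Y\to\Xb$ is proper, and it is surjective by Lemma \ref{surjective}. Hence $[\omega^{\ut}]$ is nef on $\Xb$.

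\medskip
\noindent\textbf{Step 5} (From nefness to ampleness) Suppose $f_s(\ut)>0$ for all $s\in J^+$. Let $[\omega]$ be an automorphic class that is ample on $X$. It is a combination of the $[\omega_s]$. For small rational $\epsilon>0$, the class $\mathcal{N}=[\omega^{\ut}]-\epsilon[\omega]$ is therefore nef on $\Xb$ by Step 4. Let $H$ be ample on $\Xb$, and write
\[
[\omega^{\ut}]=(\mathcal{N}+\delta H)+(\epsilon[\omega]-\delta H).
\]
The first term is ample on $\Xb$ for every rational $\delta>0$ \cite[Corollary 1.4.10]{La}. The second is ample on $X$ for small $\delta$. So $[\omega^{\ut}]$ is ample on $X$.
\end{proof}

\section{Hilbert, $U(2)$ and Siegel modular varieties}\label{examples}

For Hilbert and $U(2)$ Shimura varieties with $p$ unramified, $\bS$ has one component of type $\tilde A_1$ for each embedding $\beta$ of the totally real field. It is active when the signature at $\beta$ is $(1,1)$, and then $\tau$ interchanges its two nodes.

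We apply (\ref{adjoint}) to the $\beta$-part of the Dieudonn\'e module, twisted so that the cokernel of Frobenius is $\omega_\beta$. The class $D$ is torsion. This follows from the polarization in the Hilbert case, and it is shown in \cite[\S2.5]{Y1} for $U(2)$. So the node $s$ attached to this lattice satisfies
\[
[\omega_s]=4[\omega_\beta].
\]

At hyperspecial level, $J$ has one node in each component. At a non-exceptional node, $f_s(\ut)>0$ is the inequality (\ref{TX}). At a Lubin--Tate node it reads $t_s>0$, which is again (\ref{TX}). This recovers the criterion of \cite{Y1}.

\begin{proof}[Proof of Theorem \ref{Hilbert}]
Now $J^+=\bS$. The two nodes above $\beta$ give the classes $4[\omega_{A,\beta}]$ and $4[\omega_{A',\beta}]$. Frobenius preserves each of these two families of nodes, and $n_s=1$ for all $s$. The nodes above $\beta$ are exceptional exactly when $\sigma\beta=\beta$, and then they are Lubin--Tate nodes with $r=2$. So the stated inequalities are those of Theorem \ref{main}.

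It remains to prove necessity at a Lubin--Tate node $s$. Since $F\ne\Q$, there is another prime $\mathfrak{p}$ above $p$. On $C_s$ the relative position at $\mathfrak{p}$ has length zero, so $A[\mathfrak{p}^\infty]$ is supersingular on the part of $C_s$ above $X$. The non-ordinary locus of $X$ is proper, as it stays away from the cusps. Hence the image of $C_s$ is a complete curve in $X$, and ampleness forces $f_s(\ut)>0$.
\end{proof}

Finally, consider the Siegel variety of genus $g\ge2$ with parahoric level $J\subseteq\{0,\dots,g\}$ and universal chain $(A_j)_{j\in J}$. Here $\sigma$ acts trivially on $\bS$ and no node is exceptional. The lattice defining $A_j$ is constant on $C_i$ for $i\ne j$, and it moves on $C_j$. Automorphic classes are determined by their degrees on the test curves, so $\det\omega_{A_j}$ is a positive multiple of $[\omega_j]$. Theorem \ref{intro} gives:

\begin{theorem}
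For every prime $p$, the class $\sum_{j\in J}t_j[\det\omega_{A_j}]$ is ample on the special fiber of this Siegel variety if and only if $t_j>0$ for all $j\in J$.
\end{theorem}

\end{document}
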